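\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\title{The critical coupling for Weyl's law\\ in a self-generated magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bB}{{\bf B}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bT}{{\bf T}}
\newcommand{\one}{{\bf 1}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\Tr}{{\rm Tr\,}}
\newcommand{\supp}{{\rm supp\,}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
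\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}

\begin{document}
\maketitle

\begin{abstract}
We study fermions in a potential $V$ in three dimensions, coupled to a
classical magnetic field of energy $\beta\int\bB^2$, and minimize the total
energy over all fields. We find the leading semiclassical asymptotics at the
critical order $\beta=\kappa/h$, a problem left open by Erd\H os, Fournais
and Solovej. For the Pauli operator there is a phase transition: the
non-magnetic Weyl formula holds if and only if
$\kappa\ge\kappa_c\|V_+\|_\infty^{1/2}$, with a universal
$0<\kappa_c<\infty$. For larger, but still finite, $\kappa$ it holds with the
optimal remainder $O(h^{-1})$. The main step is a non-asymptotic Weyl estimate
that is valid for every magnetic field of finite energy.
\end{abstract}

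\bigskip\noindent
{\bf AMS 2020 Subject Classification: 81Q10, 81Q20, 35P20}

\medskip\noindent
{\it Key words:} Pauli operator, self-generated magnetic field, Weyl asymptotics.

\medskip\noindent
{\it Running title:} Critical coupling for Weyl's law

\section{Introduction}

Thomas-Fermi theory rests on Weyl's formula for the sum of the negative
eigenvalues of a Schr\"odinger operator. Erd\H os and Solovej \cite{ES} showed
that this formula, and with it the leading term in the energy of a large atom,
survives when the electrons may lower their energy by generating a magnetic
field, provided the field energy carries a large enough weight. The dependence
on this weight is the main question of Erd\H os, Fournais and Solovej in
\cite{EFS1}. They identified its critical order of magnitude and left open
what happens at that order. In this paper we show that the energy then has a
local limit, and that this limit equals the Weyl term exactly, down to a finite
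critical value of the weight.

\bigskip

For a vector potential $\bA\in H^1(\bR^3,\bR^3)$ with magnetic field
$\bB=\nabla\times\bA$, let
$$
  T_h(\bA)=[\bsigma\cdot(h\bp+\bA)]^2 \qquad\mbox{or}\qquad
  T_h(\bA)=(h\bp+\bA)^2, \qquad \bp=-i\nabla,
$$
be the Pauli or the magnetic Schr\"odinger operator. Both act on
$L^2(\bR^3)\otimes\bC^2$, and we write $T=T_1$. With $[t]_-=\min\{t,0\}$ and
$t_+=\max\{t,0\}$, the ground state energy of particles and field is
\be\label{E}
  E(\beta,h,V)=\inf_{\bA}\Big\{\Tr[T_h(\bA)-V]_-+\beta\int_{\bR^3}\bB^2\Big\}.
\ee
Without a field, the leading term as $h\to0$ is the Weyl term
\be\label{weyl}
   -C_{sc}h^{-3}\int_{\bR^3}V_+^{5/2},\qquad C_{sc}=\frac{2}{15\pi^2}.
\ee

In \cite{ES} this was shown to be the leading term of \eqref{E} for
$\beta\ge ch^{-2}$. In the same regime, and for smooth $V$, the remainder was
reduced to $O(h^{-2+\e})$ in \cite{EFS2}, which led to the Scott correction
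\cite{EFS3}. Ivrii \cite{I1,I2} obtained the optimal remainder $O(h^{-1})$ for
$\beta\ge Ch^{-7/4}|\log h|^{3/4}$. For smaller $\beta$ his bound on the
remainder is of order $h^{-3}(\beta h)^{-8/3}|\log\beta h|^2$. By \cite{EFS1},
\eqref{weyl} is the leading term whenever $\beta h\to\infty$, while for the
Pauli operator it is not if $\beta h$ is a small constant. None of these works
gives the leading term for any fixed value of $\beta h$. Our main result is the
following.

\begin{theorem}\label{thm:main}
For each of the two kinetic energies there are a convex nonincreasing function
$\cP:(0,\infty)\to[C_{sc},\infty)$ and constants
$0\le\kappa_c\le\kappa_1<\infty$ such that the following holds for every
continuous real $V$ of compact support.

1) For every $\kappa>0$,
\be\label{limit}
  \lim_{h\to0}h^3E(\kappa/h,h,V)=-\int_{\{V>0\}}V^{5/2}\,\cP\big(\kappa V^{-1/2}\big).
\ee

2) We have $\cP(t)=C_{sc}$ if and only if $t\ge\kappa_c$. Thus \eqref{weyl} is
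the leading term if and only if $\kappa\ge\kappa_c\|V_+\|_\infty^{1/2}$. In the
Pauli case $\kappa_c\ge5/(24\pi^2)$.

3) If $|V|^{3/4}\in H^1(\bR^3)$, $h>0$ and
$\beta h\ge\kappa_1\|V_+\|_\infty^{1/2}$, then
\be\label{sharp}
  \Big|E(\beta,h,V)+C_{sc}h^{-3}\int_{\bR^3}V_+^{5/2}\Big|
  \le Ch^{-1}\int_{\bR^3}\big|\nabla|V|^{3/4}\big|^2 .
\ee
\end{theorem}

{\it Remark 1.} An integration by parts shows that $|V|^{3/4}\in H^1$ for every
$V\in C_0^2(\bR^3)$. The order $h^{-1}$ in \eqref{sharp} is that of the next
term in the non-magnetic expansion. By part 2), in the Pauli case the condition
on $\beta$ is optimal up to the value of $\kappa_1$.

\medskip

{\it Remark 2.} The function $\cP$ is the pressure of the homogeneous gas in its
own field, see \eqref{Pdef}. Accordingly, $\kappa_c$ is the best constant in the
inequality
$$
  \Tr[(T(\bA)-\mu)_\Omega]_-\ge-C_{sc}\mu^{5/2}|\Omega|-\kappa_c\mu^{1/2}\int_\Omega\bB^2
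$$
for Dirichlet operators on cubes $\Omega$. The essential point is that
$\kappa_c$ is finite. Linear response to a constant field would predict the
value $1/(6\pi^2)$ in the Pauli case, so the transition occurs before this
linear instability.

\medskip

{\it Remark 3.} We do not compute $\kappa_c$, and we do not prove \eqref{sharp}
between $\kappa_c$ and $\kappa_1$. For the Schr\"odinger operator it is
conjectured in \cite{EFS1} that \eqref{weyl} is the leading term uniformly in
$\beta\ge0$, which would give $\kappa_c=0$. We confirm this only for
$\beta h\ge\kappa_1\|V_+\|_\infty^{1/2}$.

\medskip

Part 3), and with it the finiteness of $\kappa_c$, comes from an estimate for
arbitrary, not necessarily minimizing, fields.

\begin{theorem}\label{thm:sc}
Let $V$ be continuous with compact support and $|V|^{3/4}\in H^1(\bR^3)$. Then
for all $h>0$ and all $\bA\in H^1(\bR^3,\bR^3)$
\be\label{sc}
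  \Big|\Tr[T_h(\bA)-V]_-+\frac{C_{sc}}{h^3}\int_{\bR^3}V_+^{5/2}\Big|
  \le\frac Ch\int_{\bR^3}\Big(\big|\nabla|V|^{3/4}\big|^2+\|V_+\|_\infty^{1/2}\,\bB^2\Big).
\ee
\end{theorem}

To see the difficulty, take $h=V=1$. Localization to boxes of size $L$ costs
$L^{-2}$ per unit volume, and removing the field in each box costs $L^2\bB^2$.
The sum is at least $|\bB|$, which for weak fields is not controlled by any
multiple of $\bB^2$. Perturbation theory is not available either, since an
arbitrarily weak field can trap states at the Fermi level.

We use a Morawetz estimate \cite{M,PV,FV} to show that, for every $\eta$, all
but a controlled number of states within $\eta$ of the Fermi level are as spread
out as free waves. A velocity averaging argument in the spirit of \cite{GLPS}
then bounds the response of the Fermi sea. This gives a version of the positive
density Lieb-Thirring inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS}
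for an inhomogeneous magnetic background. Finally, a local form of the
Harrell-Stubbe sum rule \cite{HS} expresses the error in Weyl's formula through
this response.

Regions where the field is strong are handled by the magnetic Lieb-Thirring
inequality of \cite{LLS}: for $U\ge0$,
\be\label{lls}
  \Tr[T(\bA)-U]_-\ge-C\int U^{5/2}-C\Big(\int\bB^2\Big)^{3/4}\Big(\int U^4\Big)^{1/4}.
\ee
For the Schr\"odinger operator the last term can be omitted, and \eqref{lls} is
then the usual Lieb-Thirring inequality \cite{LT}.

\bigskip

Throughout, $C$ and $c$ are positive constants, universal unless stated
otherwise, and not necessarily the same at each occurrence. We write $B(x,r)$
for balls and $\langle x\rangle=(1+x^2)^{1/2}$.

\section{Reduction to the Main Lemmas}

We first reduce Theorem \ref{thm:sc} to potentials of order one
(Lemma \ref{lm:one}). We then state three lemmas on smooth periodic operators
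from which Lemma \ref{lm:one} will follow.

\subsection{Localization in the size of the potential}

Let $M$ be the centered Hardy-Littlewood maximal operator and put
$\cM f=(M|f|^{5/3})^{3/5}$. This function is lower semicontinuous, and
$\|\cM f\|_2\le C\|f\|_2$. For the precise representative of $f\in H^1$, the
Sobolev-Poincar\'e inequality on the balls $B(x,2^{-n}r)$ gives
\be\label{poin}
  \Big(r^{-3}\int_{B(x,r)}|f-f(x)|^{15/4}\Big)^{4/15}\le Cr\,\cM\nabla f(x),
\ee
and therefore
\be\label{lip}
  |f(x)-f(y)|\le C|x-y|\big(\cM\nabla f(x)+\cM\nabla f(y)\big).
\ee

\begin{lemma}\label{lm:one}
Let $\chi$ and $V$ be $K$-Lipschitz functions, $K\ge1$, with $0\le\chi\le1$ and
$\frac14\le V\le4$, such that $\chi$ and $\nabla V$ have compact support. Let
$\bA\in H^1$, and suppose that every point of $\supp\chi$ is within distance one
of the set $\{\cM\nabla\bA\le K\}$. Put
$$
  \cG=\int_{\bR^3}\big(|\nabla\chi|^2+|\nabla V|^2+|\nabla\bA|^2\big).
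$$
Then for every bounded $U\ge0$
\be\label{onelow}
  \Tr\big[\chi(T(\bA)-V-U)\chi\big]_-\ge-C_{sc}\int\chi^2V^{5/2}-C\cG
   -C\int_{\supp\chi}(U+U^{5/2}).
\ee
Moreover, there is an operator $0\le\gamma\le1$ with density at most $C$ such
that
\be\label{oneup}
  \Tr\big[\chi(T(\bA)-V)\chi\,\gamma\big]\le-C_{sc}\int\chi^2V^{5/2}+C\cG .
\ee
The constants depend only on $K$.
\end{lemma}

{\it Proof of Theorem \ref{thm:sc}.} We use a multiscale decomposition as in
\cite{IS}, with cutoffs adapted to level sets as in \cite{SS}. Since
$T_h(\bA)=h^2T(\bA/h)$, we may take $h=1$. We may also assume that
$\nabla\cdot\bA=0$, so that $\int|\nabla\bA|^2=\int\bB^2$, and that
$\Lambda:=\|V_+\|_\infty^{1/2}>0$. With a large constant $C_0$ define
$$
  \psi=V_+^{3/4},\qquad
  m=C_0\,\cM\Big(\big|\nabla|V|^{3/4}\big|+\Lambda^{1/2}|\nabla\bA|\Big),\qquad
  S=\{m\le\psi^{5/3}\}.
$$
It suffices to bound the left side of \eqref{sc} by $C\int m^2$. The set $S$ is
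a compact subset of $\{V>0\}$. If it is empty, then $V_+^{5/2}\le m^2$ and the
claim follows from \eqref{lls}. So let $S\neq\emptyset$, and put
$\ell=V^{-1/2}$ on $S$.

Take $y\in S$, $x\in\bR^3$ and $d=\ell(y)+|x-y|$. If $C_0$ is large,
\eqref{poin} shows that the $L^3$ norm of $\psi$ on $B(y,\ell(y))$ is at least
$c\,\ell(y)\psi(y)\ge cd^{-1/2}$. On the larger ball $B(x,d)$ this norm is at
most $Cd\,(\psi(x)+d\,m(x))$. Hence
\be\label{dist}
  \max\{\psi(x)^{5/3},m(x)\}\ge c\,(\ell(y)+|x-y|)^{-5/2}.
\ee
It follows that $\ell$ is $C_1$-Lipschitz on $S$ for some universal $C_1\ge1$.
Indeed, let $x,y\in S$ with $\ell(y)\le\ell(x)$. By \eqref{dist},
$\ell(x)\le C(\ell(y)+|x-y|)$, which settles the case $|x-y|\ge\ell(y)$.
Otherwise $\ell(x)\le C\ell(y)$, and we apply \eqref{lip} to $\psi$, which
equals $\ell^{-3/2}$ on $S$.

Extend $\ell$ to $\bR^3$ by $\ell(x)=\min_{y\in S}(\ell(y)+C_1|x-y|)$. Then
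$\ell\ge\Lambda^{-1}$, and \eqref{dist} gives
\be\label{offS}
  \ell^{-5/2}+V_+^{5/4}\le Cm\qquad\mbox{on }\bR^3\setminus S .
\ee
Almost everywhere on $S$ we have $\nabla\ell=-\frac23\ell^{5/2}\nabla\psi$.
Thus $|\nabla\ell|\le C\min\{1,\ell^{5/2}m\}$ almost everywhere on $\bR^3$.

Choose $0\le\xi\in C_0^\infty(\frac12,2)$ with $\sum_{j\in\bZ}\xi(2^jt)^2=1$ for
$t>0$, and set
$$
  \vartheta=\frac\pi2\min\Big\{1,\frac{2C_1\,{\rm dist}(\cdot,S)}{\ell}\Big\},\qquad
  \chi_j=\xi(2^j\ell)\cos\vartheta,\qquad \chi_*=\sin\vartheta .
$$
Then $\chi_*^2+\sum_j\chi_j^2=1$. Since $\nabla\vartheta=0$ almost everywhere on
$S$,
$$
  I:=|\nabla\chi_*|^2+\sum_j|\nabla\chi_j|^2\le C\ell^{-2}\min\{1,\ell^5m^2\}.
$$
By \eqref{offS}, the function $U=V_+\one_{S^c}+I$ satisfies
\be\label{Ubound}
  \ell^{-3}U+U^{5/2}\le Cm^2,\qquad U\le C\Lambda^2 .
\ee

For each $x\in\supp\chi_j$ there is $y\in S$ with
$|x-y|\le\ell(x)/(2C_1)\le2^{-j}$, and then $\ell(y)\ge\ell(x)/2$. So only
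finitely many $\chi_j$ are nonzero, and they have compact support. For these $j$
we have $2^j\le2\Lambda$ and
$\cM\nabla\bA(y)\le\Lambda^{-1/2}\ell(y)^{-5/2}\le C4^j$. Let $V_j$ be
$\ell^{-2}$ truncated to the interval $[4^{j-1},4^{j+1}]$. Then $V_j=\ell^{-2}$
on $\supp\chi_j$. With $2^{-j}$ as the unit of length, $\chi_j$, $V_j$ and $\bA$
satisfy the assumptions of Lemma \ref{lm:one} with a universal $K$. In the
original units, $\cG$ becomes
$$
  \cG_j=\int\big(8^j|\nabla\chi_j|^2+2^{-j}|\nabla V_j|^2+2^j|\nabla\bA|^2\big),
  \qquad \sum_j\cG_j\le C\int m^2,
$$
and the last integrand in \eqref{onelow} becomes $8^jU+U^{5/2}$.

Since $\chi_*=0$ on $S$, the IMS formula gives
$$
  T(\bA)-V\ge\sum_j\chi_j(T(\bA)-V_j-U)\chi_j+\chi_*(T(\bA)-U)\chi_* .
$$
We apply \eqref{onelow} to the sum and \eqref{lls} to the last term. In view of
\eqref{Ubound},
$$
  \Tr[T(\bA)-V]_-\ge-C_{sc}\int\ell^{-5}\cos^2\vartheta-C\int m^2 .
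$$
By \eqref{offS}, the first integral differs from $\int V_+^{5/2}$ by at most
$C\int m^2$. This proves the lower bound.

For the upper bound we use the trial state $\sum_j\chi_j\gamma_j\chi_j$, with
$\gamma_j$ from \eqref{oneup}. Its density is at most $C\ell^{-3}$. It remains
to bound $\ell^{-3}|V-\ell^{-2}|$ on $\supp\chi_j$. This function vanishes on
$S$. For $x\in\supp\chi_j\setminus S$ and $y$ as above, \eqref{lip} and
\eqref{offS} give
$$
 |V(x)|^{3/4}\le\psi(y)+C\ell(x)\big(m(x)+m(y)\big)\le C\ell(x)m(x).
$$
Hence $\ell^{-3}|V-\ell^{-2}|\le Cm^2$ there, by \eqref{offS} again. $\Box$

\subsection{Regular periodic operators}\label{sec:reg}

In this subsection and in Sections \ref{sec:fermi}--\ref{sec:sum} there is no
spin. Fix a period $L\ge1$ and let $\bT=\bR^3/(L\bZ)^3$. A periodic operator $X$
on $L^2(\bR^3)$ has Bloch fibers $X_k$ on $L^2(\bT)$, where $\bp$ acts as
$\bp+k$. The trace per cell $\tau(X)$ is the average of $\Tr X_k$ over the
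Brillouin zone. For a continuous kernel it equals $\int_\bT X(x,x)\rd x$. We
write $\|X\|_2^2=\tau(X^*X)$, and $\|X\|$ for the operator norm. Norms of
periodic functions are taken over $\bT$.

A {\it control function} is a continuous periodic function $b$ with
\be\label{control}
  0<b\le C,\qquad b(y)\le C\langle x-y\rangle^4b(x),\qquad Mb\le Cb .
\ee
We put $\cF=\int_\bT b^2$. The operator
$$
  H=D^2-V,\qquad D=\bp+\bA,
$$
is called {\it regular} if $\bA$ and $V$ are smooth and periodic, and
\be\label{regular}
  \tfrac14\le V\le4,\qquad |\partial^\al\bA|+|\partial^\al V|\le C_\al b\quad(\al\ne0).
\ee
A periodic function $w$ is {\it controlled} if
\be\label{controlled}
  \int_{B(x,1)}|w|\le Cb(x)\quad\mbox{for all }x,\qquad \|w\|_2^2\le C\cF .
\ee
By $D^\al$ we denote any ordered product of $|\al|$ components of $D$. A
{\it controlled perturbation} is a sum of at most $C$ quadratic forms
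$D^\al wD^{\al'}$ with $|\al|,|\al'|\le1$ and $w$ controlled. Constants below
may depend on those in \eqref{control}--\eqref{controlled}, but not on $L$ or
$\cF$.

Fix a power of two $\eta_0\ge\max\{4,\sup b\}$, on which constants may also
depend. The letter $\eta$ always runs over $\eta_0,\eta_0/2,\eta_0/4,\ldots$.
Let
$$
  P=\one(H\le0),\qquad \Pi_\eta=\one(|H|\le\eta),\qquad \Pi=\Pi_{\eta_0}\ge P,
$$
and write $P^\perp=1-P$, and similarly for other projections.

On $B(x,2)$ the constant $\bA(x)$ can be gauged away, and then the coefficients
of $H$ are bounded together with their derivatives. Interior elliptic regularity
therefore gives
\be\label{ell1}
  \sup_{B(x,1)}|D^\al u|^2\le C_\al\sum_{n=0}^{|\al|+1}\int_{B(x,2)}|H^nu|^2 .
\ee
The local $H^2$ estimate, integrated against $b(x)^2$, gives
\be\label{ell2}
  \|bD^\al u\|\le C\big(\|bu\|+\|bHu\|\big),\qquad |\al|\le2 .
\ee
By \eqref{ell1}, $D^\al\Pi$ is bounded on $L^2$ and from $L^2$ to $L^\infty$, so
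$\|wD^\al\Pi\|_2\le C\|w\|_2$. For a controlled function $w$ and a controlled
perturbation $W$ we obtain
\be\label{ell3}
  \int|w||D^\al u|^2\le C\sum_{n=0}^{|\al|+1}\int b|H^nu|^2,\qquad
  \|H^{-1/2}\Pi^\perp W\Pi\|_2^2\le C\cF .
\ee

The first main lemma, proved in Section \ref{sec:fermi}, says that $W$ is small
compared with the distance to the Fermi level, up to an error of trace
$O(\cF)$.

\begin{lemma}\label{lm:form}
For every symmetric controlled perturbation $W$ and every $\e>0$ there is a
periodic operator $\cR\ge0$ such that
$$
  \pm\Pi W\Pi\le\e|H|+\cR,\qquad \tau(\cR)\le C_\e\cF .
$$
\end{lemma}

The second, proved in Section \ref{sec:ph}, concerns particle-hole excitations.
Put
$$
  \|Q\|_H^2=\tau(Q^*|H|Q)+\tau(Q|H|Q^*).
$$

\begin{lemma}\label{lm:ph}
Let $W$ be a controlled perturbation and let $Q=P^\perp QP$ be periodic with
$\|Q\|\le C$. Then
\be\label{ph}
  |\tau(WQ)|\le C\cF+C\cF^{1/2}\|Q\|_H .
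\ee
If $X$ is a periodic differential operator of order at most one with Lipschitz
coefficients, $\|XP\|\le C$, and $[H,X]$ is a controlled perturbation, then
\be\label{phX}
  \|P^\perp XP\|_H^2\le C\cF .
\ee
\end{lemma}

The third, proved in Section \ref{sec:sum}, is Weyl's formula for regular
operators.

\begin{lemma}\label{lm:weyl}
If $U$ is periodic and Lipschitz, $|U|\le1$, and $\nabla U$ is controlled, then
$$
  \Big|\tau(U[H]_-)+\frac{C_{sc}}2\int_\bT UV^{5/2}\Big|\le C\cF .
$$
\end{lemma}

\section{Removing the rough part of the field}

{\it Proof of Lemma \ref{lm:one}.} We compare $T(\bA)-V$ with a regular
operator. Let $\Omega=\supp\chi$, which we may assume to be nonempty.

\subsection{Construction of the regular operator}

We start with a Lipschitz truncation \cite{AF}. The complement of
$\Sigma=\{\cM\nabla\bA\le K\}$ has measure at most $C\cG$. By \eqref{lip}, the
restriction of $\bA$ to $\Sigma$ has a $C$-Lipschitz extension $\bA'$. Since
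$\nabla\bA'=\nabla\bA$ almost everywhere on $\Sigma$, we have
$\int|\nabla\bA'|^2\le C\cG$. On $\Omega$, \eqref{lip} gives
$|\bA-\bA'|\le C\one_{\Sigma^c}\cM\nabla\bA$, so
\be\label{AA}
  \int_\Omega\big(|\bA-\bA'|+|\bA-\bA'|^2\big)\le C\cG .
\ee
By \eqref{poin}, on every unit ball $\one_\Omega(\bA-\bA')$ is bounded by $C$ in
$L^{15/4}$. Likewise $\one_\Omega\nabla\bA$ is bounded by $C$ in $L^{5/3}$.

The field $\bA'$ lies in $L^6\cap L^\infty$. After multiplication by a cutoff on
a very large scale it has compact support, and the bounds above remain true.
Choose $L$ so large that the supports of $\chi$, $\nabla V$ and $\bA'$ lie well
inside one cell. We extend $\chi$, $V$, $\bA'$ and all functions carrying the
factor $\one_\Omega$ periodically.

The function
$f=|\nabla\chi|+|\nabla V|+|\nabla\bA'|+\one_\Omega(|\nabla\bA|+|\bA-\bA'|)$
has integral at most $C$ over unit balls, and $\|f\|_2^2\le C\cG$. Define
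$$
  b=\langle\cdot\rangle^{-4}*\cM\big(\one_{B(0,1)}*f\big).
$$
The Coifman-Rochberg inequality $M\cM g\le C\cM g$ \cite{CR} shows that $b$ is a
control function. The maximal inequality, which also holds for periodic
functions, gives $\cF\le C\cG$. Adding a bounded constant to $b$ preserves
\eqref{control}, and for large $L$ we can do this so that
$\cG\le\cF\le C\cG$. Then $f$ is controlled.

Let $0\le\phi\in C_0^\infty(B(0,1))$ be radial with integral one, and put
$$
  \bA_0=\phi*\bA',\qquad V_0=\phi*V,\qquad D=\bp+\bA_0,\qquad H=D^2-V_0 .
$$
This operator is regular. By Newton's theorem,
$\cK=(4\pi|x|)^{-1}-\phi*(4\pi|x|)^{-1}$ has compact support. Both $\cK$ and
$\nabla\cK$ are integrable, and
\be\label{div}
  F-\phi*F=\nabla\cdot v,\qquad v=-\cK*\nabla F .
\ee
If $F$ is $V$ or a component of $\bA'$, then $v$ and its first derivatives are
bounded and controlled.

Put $\ba=\bA'-\bA_0+\one_\Omega(\bA-\bA')$. On functions supported in $\Omega$
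we have
$$
  T(\bA)-V=H+W+\ba^2,\qquad
  W=D\cdot\ba+\ba\cdot D+V_0-V+\one_\Omega\,\bsigma\cdot\bB .
$$
The last term of $W$ is absent in the Schr\"odinger case. In the rest of this
section $\tau$ includes the trace over spin, and the main lemmas are applied to
each spin component.

The perturbation $W$ is controlled. The local bounds on $\ba$ and $\bB$,
together with the diamagnetic and Sobolev inequalities, give
$\pm W\le\frac1{16}D^2+C$. We choose $\eta_0$ so large that
$\pm\Pi^\perp W\Pi^\perp\le\frac18H\Pi^\perp$. For the mixed terms,
$$
  \pm(\Pi W\Pi^\perp+\Pi^\perp W\Pi)\le\tfrac18H\Pi^\perp+8\,\Pi WH^{-1}\Pi^\perp W\Pi .
$$
With \eqref{ell3} and Lemma \ref{lm:form} we conclude that
\be\label{Wform}
  \pm W\le\tfrac12|H|+\cR,\qquad \cR\ge0,\quad\tau(\cR)\le C\cF .
\ee

\subsection{The first order term}

We claim that
\be\label{first}
  |\tau(W\chi^2P)|\le C\cF .
\ee
The Zeeman term has zero spin trace. The kernels of $P$ and $DP$ are bounded, so
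any term whose coefficient has $L^1$ norm $O(\cF)$ is harmless. This covers
$\one_\Omega(\bA-\bA')$, by \eqref{AA}, and all products of two controlled
functions.

The remaining coefficients are of the form \eqref{div}. Since
$\nabla\cdot v=\sum_ji[D_j,v_j]$, they contribute
$\sum_j\tau([D_j,W_j]P)$ up to harmless terms. Here $W_j$ is a sum of terms
$iD^\al\chi^2v_jD^{\al'}$ with $|\al|+|\al'|\le1$, so it is controlled. With
$Q_j=P^\perp D_jP$,
$$
  \tau([D_j,W_j]P)=\tau(W_j[P,D_j])=\tau(W_jQ_j^*)-\tau(W_jQ_j).
$$
This is $O(\cF)$ by \eqref{ph} and by \eqref{phX} with $X=D_j$, which proves
\eqref{first}.

Taking $X=\chi^2$ in \eqref{phX}, we also get
$\tau(WP^\perp\chi^2P)=O(\cF)$. Hence
\be\label{first2}
  |\tau(WP\chi^2P)|\le C\cF .
\ee

\subsection{Upper and lower bounds}

For \eqref{oneup} we take $\gamma=P$. Since $W$ is of first order,
$$
  \chi(H+W)\chi=\tfrac12\big(\chi^2(H+W)+(H+W)\chi^2\big)+|\nabla\chi|^2 .
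$$
So \eqref{oneup} follows from Lemma \ref{lm:weyl} with $U=\chi^2$, from
\eqref{first}, and from $\|\ba\|_2^2\le C\cF$. Here and below $V_0^{5/2}$ may be
replaced by $V^{5/2}$. Indeed, the difference of the two Weyl integrals is
$\frac52\int\chi^2V_0^{3/2}(V-V_0)+O(\cF)$, and this is $O(\cF)$ by \eqref{div}
and an integration by parts.

For \eqref{onelow}, let $0\le\gamma\le1$ have finite rank and smooth
eigenfunctions. We replace $U$ by the periodic extension of $\one_\Omega U$.
Let $\Gamma$ be the sum of the lattice translates of $\chi\gamma\chi$, formed
with the original $\chi$. Then $0\le\Gamma\le\chi^2$, and the energy of
$\chi\gamma\chi$ is at least $\tau((H+W-U)\Gamma)$. Put $\Gamma'=\chi^2-\Gamma$
and $Q=P^\perp\Gamma P$, so that
$$
  \Gamma=P\chi^2P+P^\perp\Gamma P^\perp-P\Gamma'P+Q+Q^* .
$$
Then
$$
  \tau(H\Gamma)=\tau(\chi^2[H]_-)+\cE,\qquad
  \cE:=\tau(|H|P^\perp\Gamma P^\perp)+\tau(|H|P\Gamma'P)\ge0 .
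$$
From $\Gamma^2\le\Gamma$ we get $\tau(Q^*|H|Q)\le\cE$. Writing
$Q=P^\perp\chi^2P-P^\perp\Gamma'P$, and using $\Gamma'^2\le\Gamma'$ and
\eqref{phX}, we get $\tau(Q|H|Q^*)\le2\cE+C\cF$. Now \eqref{first2},
\eqref{Wform} and \eqref{ph} give
$$
  \tau(W\Gamma)\ge-\tfrac12\cE-C\cF-C(\cF\cE)^{1/2}.
$$
Finally, $U\le2\Pi U\Pi+2\Pi^\perp U\Pi^\perp$ and
$\Pi^\perp D^2\Pi^\perp\le2H\Pi^\perp$. The Lieb-Thirring inequality for $D^2$
holds per cell, as one sees by cutting off to a large number of cells. Applied
to $\Pi^\perp\Gamma\Pi^\perp$, it yields
$$
  \tau(U\Gamma)\le\tfrac18\cE+C\int_\bT(U+U^{5/2}).
$$
We add these estimates, minimize over $\cE\ge0$ and use Lemma \ref{lm:weyl}.
This proves \eqref{onelow}. $\Box$

\section{States near the Fermi level}\label{sec:fermi}

We return to the setting of Section \ref{sec:reg}. A periodic projection
$G\le\Pi_\eta$ is called {\it $\eta$-good} if $GbG\le8\eta$. The next lemma says
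that the states in its range obey the bounds that hold for free waves in an
energy window of width $\eta$.

\begin{lemma}\label{lm:mor}
Let $G$ be $\eta$-good and let $u=Gu$ be normalized in $L^2(\bR^3)$. Then for
all $\al$, $x_0\in\bR^3$ and $R\ge1$
\be\label{mor}
  \int b|D^\al u|^2\le C_\al\eta,\qquad
  \int_{B(x_0,R)}|D^\al u|^2\le C_\al\eta R,\qquad
  |D^\al u(x_0)|^2\le C_\al\eta .
\ee
In particular, $\|wD^\al G\|_2^2\le C_\al\eta\|w\|_2^2$ for every periodic $w$.
\end{lemma}

{\it Proof.} We have $\|H^nu\|\le C\eta$ for $n\ge1$, so the first bound follows
from \eqref{ell3}. Let $\varphi(x)=(R^2+|x-x_0|^2)^{1/2}$ and
$Y=\nabla\varphi\cdot D+D\cdot\nabla\varphi$. With
$B_{kj}=\partial_kA_j-\partial_jA_k$ and summation over repeated indices,
$$
  i[H,Y]=4D_j(\partial_j\partial_k\varphi)D_k-\Delta^2\varphi+2\nabla\varphi\cdot\nabla V
  +2\big(D_kB_{kj}\partial_j\varphi+B_{kj}\partial_j\varphi\,D_k\big).
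$$
Since $|\nabla\varphi|\le1$ and $|\Delta\varphi|\le3$, the expectation of the
left side in $u$ is at most $2\|Hu\|\|Yu\|\le C\eta$. The terms with $\nabla V$
and $B_{kj}$ contribute $O(\eta)$ by the first bound. The Hessian of $\varphi$
is at least $R^2\varphi^{-3}$, and $-\Delta^2\varphi=15R^4\varphi^{-7}$. Hence
$$
  \int_{B(x_0,2R)}\big(|Du|^2+R^{-2}|u|^2\big)\le C\eta R .
$$
Let $\theta$ be a standard cutoff between $B(x_0,R)$ and $B(x_0,2R)$. Then
$$
  \int\theta V|u|^2=\int\theta|Du|^2-\frac12\int(\Delta\theta)|u|^2
   -{\rm Re}\,\langle\theta u,Hu\rangle\le C\eta R .
$$
As $V\ge\frac14$, this is the second bound for $|\al|=0$. The remaining bounds
follow from it and \eqref{ell1}. $\Box$

\bigskip

Next we count the states that are not good. Define
$$
  J_\eta=\one(\Pi_\eta b\Pi_\eta>2\eta),\qquad N_\eta=\tau(J_\eta),\qquad
  \cF_\eta=\eta\int_\bT b\,\one(b>\eta).
$$
Note that $\Pi_\eta-J_\eta$ is $\eta$-good and that $\sum_\eta\cF_\eta\le2\cF$.

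\begin{lemma}\label{lm:count}
We have $\sum_\eta\eta N_\eta\le C\cF$.
\end{lemma}

{\it Proof.} For $\eta<\eta_0$, let $G$ project onto the intersection of the
ranges of $J_\eta$ and $\Pi_{2\eta}-J_{2\eta}$. Both ranges lie in that of
$\Pi_{2\eta}$. Counting dimensions in each fiber gives
$\tau(G)\ge N_\eta-N_{2\eta}$. Since $G$ is $2\eta$-good, $G(x,x)\le C\eta$.
Since $G\le J_\eta$,
$$
  2\eta\,\tau(G)\le\tau(bG)\le\eta\,\tau(G)+C\cF_\eta .
$$
Thus $N_\eta-N_{2\eta}\le C\cF_\eta/\eta$. As $N_{\eta_0}=0$, we get
$N_\eta\le C\sum_{\eta'\ge\eta}\cF_{\eta'}/\eta'$. Multiply by $\eta$ and sum.
$\Box$

\bigskip

{\it Proof of Lemma \ref{lm:form}.} We adapt an idea of Rumin \cite{R}. Let
$\zeta_\eta$ be the characteristic function of $\{\eta/2<b\le\eta\}$. Then
$$
  b\le\sum_\eta\eta\zeta_\eta\le2\sum_\eta\eta\,\Pi_\eta^\perp
    +2\sum_\eta\eta\,\Pi_\eta\zeta_\eta\Pi_\eta .
$$
The first term on the right is at most $4|H|$. By Lemmas \ref{lm:mor} and
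\ref{lm:count}, the trace of the second is at most
$C\sum_\eta\eta\,(\eta\int_\bT\zeta_\eta+N_\eta)\le C\cF$.

A large multiple of $b$ is also a control function, with larger constants and a
larger $\eta_0$. Hence for every $\e>0$ we have $b\le\e|H|+\cR$ with $\cR\ge0$
and $\tau(\cR)\le C_\e\cF$. By the Schwarz inequality and \eqref{ell3},
$\pm\Pi W\Pi\le C\sum_{n=0}^2\Pi H^nbH^n\Pi$. Since $H\Pi$ is bounded, the lemma
follows. $\Box$

\section{Particle-hole excitations}\label{sec:ph}

If only the density of states were used, every dyadic energy shell would
contribute a term of the same size to \eqref{ph}, and the sum would diverge. We
show that the shell $|H|\sim\eta$ couples essentially only to the frequencies of
order $\eta$ in the perturbation.

Fix a smooth radial function $\Phi$ that equals one on $B(0,1)$ and vanishes
outside $B(0,2)$. For $q\in2^{\bZ}$ put $\Phi_q=\Phi(\bp/q)$ and
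$\Psi_q=\Phi_q-\Phi_{q/2}$. These multipliers act on periodic functions and are
uniformly bounded on all $L^p(\bT)$.

\subsection{An averaging lemma}

\begin{lemma}\label{lm:av}
Let $G$ be $\eta$-good and let $Q=GQG$ be periodic with $\|Q\|\le C$. For
$|\al|,|\al'|\le1$ put $X=D^\al QD^{\al'}$, $\varrho(x)=X(x,x)$ and
$\nu=\eta\|Q\|_2^2+\cF_\eta$. Then $|\varrho|\le C\eta$, and
$$
  \|\Psi_q\varrho\|_2^2\le C(\eta/q)^{1/180}\,\nu\qquad\mbox{for }q\ge\eta .
$$
\end{lemma}

{\it Proof. Step 1: kernel bounds.} For a periodic operator $Y$ with smooth
kernel define
$$
  f_Y(x,r)=e^{i\bA(x)\cdot r}\,Y(x+r/2,x-r/2),\qquad x\in\bT,\ r\in\bR^3 .
$$
If $Y=D^{\al_1}QD^{\al_2}$, then
\be\label{ker}
\begin{split}
  &|f_Y|\le C\eta,\qquad \int_\bT|f_Y|^2\rd x\le C\nu,\qquad
  \int_\bT b\,|f_Y|^2\rd x\le C\langle r\rangle^4\eta\nu,\\
  &\int_\bT\int_{|r|\le R}|f_Y|^2\rd r\,\rd x\le CR\nu\qquad(R\ge1).
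\end{split}
\ee
The first bound follows from the last bound in \eqref{mor}, used on both sides
of $Q$. For the others, write $Y(\cdot,z)=D^{\al_1}u_z$, where
$u_z=(QD^{\al_2})(\cdot,z)$ lies in the range of $G$. We apply \eqref{mor} to
$u_z$ and use
$$
 \int_\bT\|u_z\|^2\rd z\le C\|Q\|_2^2,\qquad
 \int_\bT b(z)\|u_z\|^2\rd z=\|QD^{\al_2}b^{1/2}\|_2^2\le C\eta\|Q\|_2^2 .
$$
The same argument, applied to $X_-=D^\al QHD^{\al'}$ and to the adjoint of
$X_+=D^\al HQD^{\al'}$, gives $\int_\bT|f_{X_\pm}|^2\rd x\le C\eta^2\nu$.

Since $\nabla\varrho(x)=i[D,X](x,x)$, \eqref{ker} implies
$\|\Psi_q\varrho\|_2^2\le Cq^{-2}\nu$. This proves the lemma if $q\ge1/\eta$. So
we assume $\eta\le q\le1/\eta$ and put
$$
  R=(q/\eta)^{1/60},\qquad\mbox{so that}\quad R\ge1,\quad R^{30}\eta\le1 .
$$

{\it Step 2: two equations.} Let $f=f_X$ and $\bp_\pm=\bp_r\pm\frac12\bp_x$.
Direct differentiation gives
$$
  f_{DY}=(\bp_++a_+)f_Y,\qquad f_{YD}=(\bp_-+a_-)f_Y,
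$$
where $a_\pm=\bA(x\pm r/2)-\bA(x)\mp\frac12\nabla_x(\bA(x)\cdot r)$. The
functions $a_\pm$, their first derivatives and $V(x\pm r/2)-V(x)$ are bounded by
$C\langle r\rangle^5b(x)$. The commutator $[H,D_j]$ has coefficients $O(b)$.
Applying the formulas twice, we find that $s_\pm:=(\bp_\pm^2-V(x))f$ satisfies
$$
  |s_\pm-f_{X_\pm}|\le C\langle r\rangle^{10}\,b(x)\sum_Y|f_Y|,
$$
with a finite sum over operators $Y$ as in \eqref{ker}.

We now take norms on $\bT\times\{|r|\le R\}$. Using $b^2\le Cb$ and
$\bp_r=\frac12(\bp_++\bp_-)$, we get from \eqref{ker}
\be\label{s1}
  \|f\|_2^2+\|\bp_rf\|_2^2\le CR\nu,\qquad
  \|s_\pm\|_2^2\le CR^{27}\eta\nu\le C\nu/R .
\ee
If we treat the sets $\{b\le\eta\}$ and $\{b>\eta\}$ separately, we also get
\be\label{s2}
  s_+-s_-=s'+s'',\qquad \|s'\|_2^2\le CR^{23}\eta^2\nu,\qquad \|s''\|_1\le CR^{13}\nu .
\ee
The operator $\cL=V-\frac14\bp_x^2$ is self-adjoint on $L^2(\bT)$, and
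$\cL\le4$. Adding and subtracting the definitions of $s_\pm$ gives
\be\label{two}
  (\bp_r^2-\cL)f=\tfrac12(s_++s_-),\qquad 2\bp_r\cdot\bp_xf=s'+s'' .
\ee

{\it Step 3: the distribution of directions.} Let $\theta(r)$ be a standard
cutoff to $\{|r|\le R\}$ with $\theta(0)=1$, and let
$$
  g(x,k)=(2\pi)^{-3}\int e^{-ik\cdot r}\theta(r)f(x,r)\rd r .
$$
Then $\varrho=\int g\,\rd k$. The first equation in \eqref{two} and \eqref{s1}
give $\|(k^2-\cL+i/R)g\|_2^2\le C\nu/R$. For $\omega\in S^2$ define
$$
  n(x,\omega)=\int_0^3g(x,t\omega)\,t^2\rd t .
$$
We expand in eigenfunctions of $\cL$ and use the Schwarz inequality. Uniformly
in $\lambda\le4$,
$$
  \int_0^3\frac{t^2\,\rd t}{(t^2-\lambda)^2+R^{-2}}\le CR,\qquad
  \int_{|k|>3}\frac{\rd k}{(k^2-\lambda)^2}\le C .
$$
Therefore
\be\label{n1}
  \|n\|_{L^2(\bT\times S^2)}^2\le C\nu,\qquad
  \Big\|\varrho-\int_{S^2}n\,\rd\omega\Big\|_2^2\le C\nu/R .
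\ee
By the second equation in \eqref{two}, $2k\cdot\bp_xg$ is the Fourier transform
of
$$
  \theta s'+\theta s''+2\bp_x\cdot\big((\bp_r\theta)f\big),
  \qquad\mbox{where}\quad \|(\bp_r\theta)f\|_2^2\le C\nu/R .
$$
We put $k=t\omega$ and integrate against $t\,\rd t$ over $[0,3]$. For the $L^2$
terms we use $|\int_0^3Ft\,\rd t|^2\le3\int_0^3|F|^2t^2\rd t$. The Fourier
transform of $\theta s''$ is bounded by $\int_{|r|\le R}|s''|\rd r$. This gives
the transport equation
\be\label{n2}
\begin{split}
  &\omega\cdot\nabla_xn=\sigma'+\sigma''+\nabla_x\cdot j,\\
  &\|\sigma'\|_2^2\le CR^{23}\eta^2\nu,\qquad \|\sigma''\|_1\le CR^{13}\nu,\qquad
  \|j\|_2^2\le C\nu/R,
\end{split}
\ee
with norms on $\bT\times S^2$.

{\it Step 4: averaging.} Let $t_0=R^{1/3}/q$. We have
$$
  n(x,\omega)=\frac1{t_0}\int_0^{t_0}n(x+t\omega,\omega)\rd t
   -\int_0^{t_0}\Big(1-\frac t{t_0}\Big)(\omega\cdot\nabla_xn)(x+t\omega,\omega)\rd t .
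$$
Apply $\Psi_q$ and integrate over $\omega$. At frequency $\xi$, the first term
multiplies $\wh n(\xi,\omega)$ by a number of modulus at most
$\min\{1,2/(t_0|\xi\cdot\omega|)\}$. The square of this bound has integral at
most $C/(t_0|\xi|)$ over $S^2$. By \eqref{n1} and \eqref{n2}, it follows that
$\Psi_q\varrho=F'+F''$ with
$$
  \|F'\|_2^2\le C\nu\Big(\frac1R+\frac1{t_0q}+\frac{t_0^2q^2}R+t_0^2\eta^2R^{23}\Big),
  \qquad \|F''\|_1\le Ct_0R^{13}\nu .
$$
Since $t_0\eta=R^{1/3-60}$, both $\|F'\|_2^2$ and $\eta\|F''\|_1$ are at most
$CR^{-1/3}\nu$. Finally, $|\Psi_q\varrho|\le C\eta$, so
$$
  \|\Psi_q\varrho\|_2^2\le\|\Psi_q\varrho\|_2\|F'\|_2+C\eta\|F''\|_1 .
$$
Hence $\|\Psi_q\varrho\|_2^2\le CR^{-1/3}\nu$. $\Box$

\subsection{Summation over the energy shells}

{\it Proof of Lemma \ref{lm:ph}.} We may assume that $W=D^\al wD^{\al'}$ with
$w$ real. By \eqref{ell3}, $|\tau(W\Pi^\perp Q)|\le C\cF^{1/2}\|Q\|_H$, so we
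may also assume that $Q=\Pi Q\Pi$.

{\it Step 1: removing the bad states.} Consider the shells
$\one(\eta/2<\pm H\le\eta)$. In each of them, let $G_\eta^\pm$ be the spectral
projection onto $[0,2\eta]$ of the compression of $b$ to that shell. By the
min-max principle, the rest of the shell has trace at most $N_\eta$. Put
$$
  G_\eta=G_\eta^++G_\eta^-,\qquad G_{\le\eta}=\sum_{\eta'\le\eta}G_{\eta'},\qquad
  G=G_{\le\eta_0},\qquad J=\Pi-G .
$$
These projections commute with $P$. The projection $G_{\le\eta}$ is $\eta$-good,
because
$\|b^{1/2}G_{\le\eta}\|^2\le\sum_{\eta'\le\eta,\pm}\|b^{1/2}G^\pm_{\eta'}\|^2\le8\eta$.
Moreover $G|H|G\le2|H|$, and $\tau(|H|J)\le C\cF$ by Lemma \ref{lm:count}.

Let $Y$ be $|w|^{1/2}D^\al\Pi$ or $|w|^{1/2}D^{\al'}\Pi$. Lemma \ref{lm:form}
gives $Y^*Y\le|H|+\cR$ with $\tau(\cR)\le C\cF$. Hence
$$
  \|YJ\|_2^2\le C\cF,\qquad \|YQ^*\|_2^2+\|YGQ\|_2^2\le C(\|Q\|_H^2+\cF).
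$$
Since $Q-GQG=JQ+GQJ$, the Schwarz inequality shows that this difference obeys
the bound \eqref{ph}. We are left with
$$
  GQG=\sum_\eta Q_\eta,\qquad Q_\eta=G_\eta QG_{\le\eta}+G_{\le\eta/2}QG_\eta .
$$
Let $\varrho_\eta(x)=(D^{\al'}Q_\eta D^\al)(x,x)$ and
$\nu_\eta=\eta\|Q_\eta\|_2^2+\cF_\eta$. Then
$$
  \tau(WGQG)=\sum_\eta\int_\bT w\varrho_\eta,\qquad
  \sum_\eta\nu_\eta\le2\|Q\|_H^2+2\cF .
$$
In the term with index $\eta$ we write $w=\Phi_\eta w+\sum_{q>\eta}\Psi_qw$.

{\it Step 2: high frequencies.} Let $w_q$ be the $L^2$ norm of the part of $w$
with frequencies $q/2\le|\xi|\le2q$, so that $\sum_qw_q^2\le C\cF$. By Lemma
\ref{lm:av} and Young's inequality,
$$
  \sum_\eta\sum_{q>\eta}\Big|\int_\bT(\Psi_qw)\varrho_\eta\Big|
  \le C\sum_\eta\sum_{q>\eta}\Big(\frac\eta q\Big)^{1/360}w_q\,\nu_\eta^{1/2}
  \le C\cF^{1/2}\Big(\sum_\eta\nu_\eta\Big)^{1/2}.
$$

{\it Step 3: low frequencies.} By \eqref{controlled} and \eqref{control},
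$|\Phi_\eta w|\le CMb\le C_2b$. Let $v_\eta$ be $\Phi_\eta w$ truncated to the
interval $[-C_2\eta,C_2\eta]$. Then $|\Phi_\eta w-v_\eta|\le Cb\one(b>\eta)$.
Since $|\varrho_\eta|\le C\eta$, replacing $\Phi_\eta w$ by $v_\eta$ costs
$C\cF_\eta$, and these errors sum to $C\cF$. It remains to bound
$\sum_\eta\tau(W_\eta Q_\eta)$, where $W_\eta=D^\al v_\eta D^{\al'}$.

Fix $\eta$, and write $\wt X=G_{\le\eta}XG_{\le\eta}$ for any $X$. The operator
$\wt H$ leaves the range of each $G_{\eta'}^\pm$, $\eta'\le\eta$, invariant, and
its spectrum there lies in $\pm[\eta'/2,\eta']$. Since $Q=P^\perp QP$, the
operator $Q_\eta$ only connects eigenvalues of the fibers of $\wt H$ that differ
by at least $\eta/2$. Hence
\be\label{gap}
  |\tau(W_\eta Q_\eta)|\le\frac2\eta\,\big\|[\wt H,\wt W_\eta]\big\|_2\|Q_\eta\|_2
  \le2\eta^{-3/2}\big\|[\wt H,\wt W_\eta]\big\|_2\,\nu_\eta^{1/2}.
\ee
So it suffices to prove that
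\be\label{comm}
  \sum_\eta\eta^{-3}\big\|[\wt H,\wt W_\eta]\big\|_2^2\le C\cF .
\ee
We have $G_{\le\eta}H=\wt H+G_{\le\eta}HJ$, where
$\|G_{\le\eta}HJ\|_2^2\le2\sum_{\eta'\le\eta}\eta'^2N_{\eta'}$. Also
$\|\Pi W_\eta\Pi\|\le C\eta$. Therefore
$$
  \eta^{-3}\big\|[\wt H,\wt W_\eta]\big\|_2^2\le
  2\eta^{-3}\big\|G_{\le\eta}[H,W_\eta]G_{\le\eta}\big\|_2^2
  +C\sum_{\eta'\le\eta}\frac{\eta'}{\eta}\,\eta'N_{\eta'} .
$$
The last term sums to $C\cF$ by Lemma \ref{lm:count}.

The form $[H,W_\eta]$ is a finite sum of terms $X=D^{\al_1}uD^{\al_2}$, in which
$|u|$ is bounded by a constant times one of the functions
$$
  |\nabla\Phi_\eta w|,\qquad b^2\one(b\le\eta),\qquad \eta\,b\,\one(b>\eta).
$$
In the first two cases, Lemma \ref{lm:mor} gives
$\|\wt X\|_2^2\le C\eta\|u\|_2^2$. In the third case it gives
$\|\wt X\|\le C\eta^2$ and $\tau(|\wt X|)\le C\eta\cF_\eta$, so
$\|\wt X\|_2^2\le C\eta^3\cF_\eta$. Altogether,
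$$
  \eta^{-3}\big\|G_{\le\eta}[H,W_\eta]G_{\le\eta}\big\|_2^2\le
  C\eta^{-2}\|\nabla\Phi_\eta w\|_2^2+C\eta^{-2}\int_\bT b^4\one(b\le\eta)+C\cF_\eta .
$$
Each term sums to at most $C\cF$, the first by Parseval's identity. This proves
\eqref{comm}, and hence \eqref{ph}.

For \eqref{phX}, let $Q=P^\perp XP$. Then $\|Q\|_H$ is finite, and
$\|Q\|_H^2=\tau([H,X]^*Q)$. By \eqref{ph} this is at most
$C\cF+C\cF^{1/2}\|Q\|_H$, which gives the claim. $\Box$

\section{Semiclassics: proof of Lemma \ref{lm:weyl}}\label{sec:sum}

For a smooth periodic $U$ put
$$
  \|U\|_*=\|U\|_\infty+\max_{1\le|\al|\le3}\|b^{-1}\partial^\al U\|_\infty,
$$
and define the error in Weyl's formula for a function $g$ by
$$
  {\rm Err}(U,g)=\tau(Ug(H))-(2\pi)^{-3}\int_\bT\int_{\bR^3}U(x)\,g(p^2-V(x))\,\rd p\,\rd x .
$$
Let $g_n(\lambda)=|[\lambda]_-|^n$. We need to estimate ${\rm Err}(U,g_1)$.

\subsection{A local sum rule}

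For a function $F(\lambda,\lambda')$ and periodic operators $X,Y$, let
$\langle F;X,Y\rangle$ be the Brillouin zone average of
$\sum_{m,n}F(\lambda_m,\lambda_n)X_{mn}Y_{nm}$. Here the matrix elements are
taken in an eigenbasis of $H_k$, with eigenvalues $\lambda_n$.

Let $g$ be $g_n$ with $n\ge2$, or $e^{-t\lambda}$ with ${\rm Re}\,t>0$. Let
$g^{[1]}(\lambda,\lambda')$ be its difference quotient, equal to $g'$ on the
diagonal. Put $X_j=\frac12(UD_j+D_jU)$. The trace of $X_jg(H)$ in the fiber $k$
is periodic in $k$, so its $k_j$-derivative has average zero. We have
$\partial_{k_j}X_j=U$ and $\partial_{k_j}H=2D_j$. First order perturbation
theory therefore gives
$$
  3\tau(Ug(H))+2\sum_j\langle g^{[1]};X_j,D_j\rangle=0 .
$$
On the other hand,
$\sum_j(X_jD_j+D_jX_j)=UD^2+D^2U+\frac12\Delta U$ and $D^2=H+V$. With
$$
  K_g(\lambda,\lambda')=g'(\lambda)+g'(\lambda')-2g^{[1]}(\lambda,\lambda')
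$$
we arrive at
\be\label{sumrule}
  3\tau(Ug(H))+2\tau\big(U(H+V)g'(H)\big)
  =\sum_j\langle K_g;X_j,D_j\rangle-\tfrac12\tau\big((\Delta U)g'(H)\big).
\ee
The phase space analogue of the left side vanishes, by an integration by parts
in $p$.

To estimate the right side we may take $U$ real. We use two consequences of the
Schwarz inequality. Suppose that $\omega\ge0$ and
$|K_g|\le(\lambda-\lambda')^2(\omega(\lambda)^2+\omega(\lambda')^2)$. Then
\be\label{S1}
  |\langle K_g;X_j,D_j\rangle|\le2\,\|[H,X_j]\omega(H)\|_2\,\|[H,D_j]\omega(H)\|_2 .
\ee
Suppose next that
$|f(\lambda)-f(\lambda')|\le|\lambda-\lambda'|(\omega(\lambda)^2+\omega(\lambda')^2)$.
For a real vector field $v$, the identity
$\tau((\nabla\cdot v)f(H))=i\sum_j\tau(v_j[f(H),D_j])$ gives
\be\label{S2}
  |\tau((\nabla\cdot v)f(H))|\le2\sum_j\|v_j\,\omega(H)\|_2\,\|[H,D_j]\omega(H)\|_2 .
\ee
The commutators $[H,D_j]$ and $[H,X_j]$ have order at most two, and their
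coefficients are bounded by $Cb$ and $C\|U\|_*b$, respectively. The error
formula for the trapezoidal rule gives
$|K_g|\le\frac16(\lambda-\lambda')^2\sup|g'''|$, with the supremum taken between
$\lambda$ and $\lambda'$.

\subsection{Smooth functions of $H$}

Let ${\rm Re}\,z=1$, $0<s\le1$ and $g(\lambda)=e^{-sz\lambda}$. The diamagnetic
inequality gives $\|be^{-sH/2}\|_2^2\le Cs^{-3/2}\cF$. Then \eqref{ell2} gives
$\|bD^\al e^{-sH/2}\|_2^2\le Cs^{-7/2}\cF$ for $|\al|\le2$. We apply \eqref{S1}
and \eqref{S2}, with multiples of $e^{-s\lambda/2}$ as $\omega$. The right side
of \eqref{sumrule} is then bounded by
$$
  C\big(|sz|^3s^{-7/2}+|sz|^2s^{-5/2}\big)\|U\|_*\cF\le C|z|^3s^{-1/2}\|U\|_*\cF .
$$
Put $U_s=Ue^{(1-s)zV}$, so that $\|U_s\|_*\le C|z|^3\|U\|_*$, and let
$$
  y(s)=s^{3/2}\,\tau\big(U_se^{-szH}\big).
$$
Then $2s^{-1/2}y'(s)$ is the left side of \eqref{sumrule} with $U_s$ in place of
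$U$. Hence $|y'(s)|\le C|z|^6\|U\|_*\cF$.

The leading short time asymptotics of the heat kernel, which extends to complex
$z$ by Vitali's theorem, gives $y(0+)=(4\pi z)^{-3/2}\int_\bT Ue^{zV}$. This is
the phase space integral for $e^{-z\lambda}$. Thus
$$
  |{\rm Err}(U,e^{-z\,\cdot})|=|y(1)-y(0+)|\le C|z|^6\|U\|_*\cF .
$$
Since $g_7(\lambda)=\frac{7!}{2\pi i}\int_{{\rm Re}\,z=1}e^{-z\lambda}z^{-8}\rd z$,
we conclude that
\be\label{g7}
  |{\rm Err}(U,g_7)|\le C\|U\|_*\cF .
\ee

\subsection{Descent to the sum of the eigenvalues}

Let $g=g_n$ with $2\le n\le7$. We claim that the right side of \eqref{sumrule}
is $O(\|U\|_*\cF)$. For the term with $\Delta U$ we use \eqref{S2} with
$\omega=C\one(\lambda\le0)$. For the other term we use \eqref{S1} with the same
$\omega$ if $n\ge3$. If $n=2$, then $K_g$ vanishes unless $\lambda$ and
$\lambda'$ have opposite signs, and in that case
$$
  |K_g|=\frac{2|\lambda\lambda'|}{|\lambda-\lambda'|}\le\frac12|\lambda-\lambda'| .
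$$
Therefore, by \eqref{phX},
$$
  |\langle K_g;X_j,D_j\rangle|\le\|P^\perp X_jP\|_H\,\|P^\perp D_jP\|_H\le C\|U\|_*\cF .
$$
Since $\lambda g_n'=ng_n$ and $g_n'=-ng_{n-1}$, we have shown that
$$
  \big|(3+2n)\,{\rm Err}(U,g_n)-2n\,{\rm Err}(UV,g_{n-1})\big|\le C\|U\|_*\cF .
$$
Moreover $\|U/V\|_*\le C\|U\|_*$. Starting from \eqref{g7}, we reach
$|{\rm Err}(U,g_1)|\le C\|U\|_*\cF$ in six steps.

Finally, let $U$ be as in Lemma \ref{lm:weyl}. By \eqref{div},
$U=\phi*U+\nabla\cdot v$, where $\|\phi*U\|_*\le C$ and $\|v\|_2^2\le C\cF$. The
trace $\tau((\nabla\cdot v)g_1(H))$ is $O(\cF)$ by \eqref{S2}. So is
$\int_\bT(\nabla\cdot v)V^{5/2}$, after an integration by parts. This proves
Lemma \ref{lm:weyl} and completes the proof of Theorem \ref{thm:sc}. $\Box$

\section{The critical coupling: proof of Theorem \ref{thm:main}}

Part 3) follows from Theorem \ref{thm:sc}, with $\kappa_1$ equal to the constant
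in \eqref{sc} and with $\bA=0$ as a trial field.

For part 1), scaling gives $E(\kappa/h,h,V)=E(\kappa,1,V_h)$, where
$V_h(x)=V(hx)$. Let $\Omega_L=(0,L)^3$, and let a subscript $\Omega_L$ denote
Dirichlet boundary conditions. For $\kappa>0$ and $\mu\in\bR$ define
\be\label{Pdef}
  \cP(\kappa,\mu)=\sup_{L>0}\ \sup_{\bA\in H^1(\Omega_L)}\frac1{L^3}
  \Big\{-\Tr\big[(T(\bA)-\mu)_{\Omega_L}\big]_--\kappa\int_{\Omega_L}\bB^2\Big\}.
\ee
This function is jointly convex, nonincreasing in $\kappa$, and zero for
$\mu\le0$. Put $\cP(t)=\cP(t,1)$. By scaling,
$\cP(\kappa,\mu)=\mu^{5/2}\cP(\kappa\mu^{-1/2})$ for $\mu>0$.

\medskip

{\it Upper bound.} Given $\bA\in H^1(\Omega_L)$, extend it to a $2L$-periodic
field by reflecting it, as a one-form, in the faces of the cube. The tangential
components match across the faces, so the curl is locally square integrable. On
each reflected cube the Dirichlet operator is unitarily equivalent to the
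original one. In the Pauli case the equivalence includes conjugation by a Pauli
matrix.

Take finitely many disjoint cubes $\Omega^{(i)}$ with $V\ge\mu_i$ on
$\Omega^{(i)}$. Fill each $h^{-1}\Omega^{(i)}$ with such a periodic field, and
cut it off in a boundary layer of unit width. The cutoff costs $O(h^{-2})$. The
divergence free part of the resulting vector potential lies in $H^1(\bR^3)$ and
is gauge equivalent to it. Using the Dirichlet eigenfunctions of the small cubes
as trial states, we get
\be\label{up}
  \limsup_{h\to0}h^3E(\kappa,1,V_h)\le-\sum_i|\Omega^{(i)}|\,\cP(\kappa,\mu_i).
\ee
By \eqref{lls}, the left side is at least $-C\int(V_+^{5/2}+\kappa^{-3}V_+^4)$.
So $\cP(\kappa,\mu)$ is finite, and by convexity it is continuous. The right
side of \eqref{up} can therefore be made to approach $-\int\cP(\kappa,V)$.

\medskip

{\it Lower bound.} Fix $0<\e<\kappa$. We first localize with
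$\theta_0^2+\theta_1^2=1$, where $\theta_0=1$ on $\supp V_h$, $\theta_0$ is
supported in a ball of radius $C_V/h$, and $|\nabla\theta_i|\le Ch$. By
\eqref{lls}, the outer part contributes at least $-C_{\e,V}-\e\int\bB^2$ for
$h\le1$.

Next choose a real $\xi\in C_0^\infty(\Omega_L)$ with
$$
  \int\xi^2=1,\qquad \xi^2\le(1+\e)L^{-3},\qquad \int|\nabla\xi|^2\le C_\e L^{-2}.
$$
We apply the IMS formula with the translates $\xi(\cdot-y)$, $y\in\bR^3$, to the
inner part, and use $\int\bB^2=L^{-3}\int\rd y\int_{y+\Omega_L}\bB^2$. By
\eqref{Pdef}, for small $h$,
$$
  E(\kappa,1,V_h)\ge-(1+\e)\int_{|y|\le2C_V/h}
  \cP\Big(\frac{\kappa-\e}{1+\e},\ \sup_{y+\Omega_L}V_h+\frac{C_\e}{L^2}+Ch^2\Big)\rd y-C_{\e,V}.
$$
Multiply by $h^3$ and let $h\to0$, $L\to\infty$ and $\e\to0$, in this order.
Since $\cP$ is continuous, \eqref{limit} follows.

\medskip

{\it The threshold.} Taking $\bA=0$ and $L\to\infty$ in \eqref{Pdef} shows that
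$\cP(t)\ge C_{sc}$. Now take $V\in C_0^\infty$ with $0\le V\le1$ and $V=1$ on a
ball. Comparing \eqref{limit} with \eqref{sharp} at $\kappa=\kappa_1$, we find
$\cP(\kappa_1)=C_{sc}$. Define $\kappa_c=\inf\{t>0:\cP(t)=C_{sc}\}$. Then
$\kappa_c\le\kappa_1$, and the first two statements of part 2) follow from the
monotonicity and continuity of $\cP$.

In the Pauli case, take a constant field of strength $B$ and let $L\to\infty$.
At $\mu=1$ the lowest Landau band alone has pressure $B/(3\pi^2)$, see
\cite{LSY}. Hence
$$
  \cP(t)\ge\sup_{B>0}\Big(\frac B{3\pi^2}-tB^2\Big)=\frac1{36\pi^4t},
$$
which exceeds $C_{sc}$ for $t<5/(24\pi^2)$. $\Box$

\end{document}
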